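\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=30mm, left=30mm, right=30mm, bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Id}{Id}
\newcommand{\cco}{\overline{\mathrm{co}}\,}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
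\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{On nonlinear Markov processes for arbitrary solution flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rehmeier and R\"ockner proved that a solution flow of a nonlinear Fokker--Planck--Kolmogorov equation consists of the one-dimensional time marginals of a nonlinear Markov process in the sense of McKean, provided that each curve of the flow is an extreme solution of its linearized equation. We remove this hypothesis. For Borel coefficients, which may be degenerate, a family of probability solutions is represented by a nonlinear Markov process of weak solutions to the McKean--Vlasov SDE if and only if it has the flow property. In the linear case we obtain that the path law in the superposition principle can always be chosen Markov. Both results follow from a selection theorem: every nonempty compact convex set of path laws with common marginals which is closed under concatenation contains a Markov law. Further consequences are a nonlinear Markov selection for all McKean--Vlasov SDEs with bounded continuous coefficients, Markov representations of Wasserstein curves of finite energy in every dimension, and Kellerer's theorem in $\R^d$ for the natural filtration. Examples show that in this generality neither uniqueness nor the usual strong Markov property can be expected.
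\end{abstract}

\noindent\textbf{Keywords:} Nonlinear Markov process, Fokker--Planck--Kolmogorov equation, McKean--Vlasov SDE, superposition principle, Markov selection, solution flow, Kellerer's theorem\\
\textbf{2020 MSC:} Primary 60J25, 35Q84, 60H30; Secondary 60G44, 60J60, 46B22

\section{Introduction}

This paper determines which families of solutions to a nonlinear Fokker--Planck--Kolmogorov equation (FPKE) are the one-dimensional time marginals of a nonlinear Markov process, in the sense proposed by McKean \cite{McK} and made precise by Rehmeier and R\"ockner \cite{RR}. We show that the evident necessary condition, the flow property, is also sufficient.

\textbf{1.1 Linear situation.}
Let $(\mu_t)_{t\ge s}$ be a weakly continuous curve of probability measures on $\R^d$ which solves
\begin{equation}\label{intro:lin}
\partial_t\mu_t=\partial^2_{ij}\big(a_{ij}(t,x)\mu_t\big)-\partial_i\big(b_i(t,x)\mu_t\big),\qquad a=\tfrac12\sigma\sigma^T .
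\end{equation}
Under a mild integrability condition, the superposition principle \cite{AGS,Fig,Tre,BRS} provides a weak solution to $dX_t=b(t,X_t)dt+\sigma(t,X_t)dB_t$ with marginals $\mu_t$. This solution need not be Markov, because trajectories which meet may continue in a way that depends on their past. It is Markov if \eqref{intro:lin} has suitable uniqueness properties, see \cite{Tre} and \cite[Sect.~2.1]{BCR}. Without uniqueness, Krylov's method \cite{Kry}, \cite[Ch.~12]{SV} selects a Markov family when the coefficients are bounded and continuous. However, that method also selects the marginals, so it does not represent a given solution to \eqref{intro:lin}.

\textbf{1.2 McKean's program and the extremality condition.}
In the nonlinear case one considers
\begin{equation}\label{FPE}\tag{FPE}
\partial_t\mu_t=\partial^2_{ij}\big(a_{ij}(t,\mu_t,x)\mu_t\big)-\partial_i\big(b_i(t,\mu_t,x)\mu_t\big),\quad t\ge s,\quad \mu_s=\zeta,
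\end{equation}
and the distribution-dependent (or McKean--Vlasov) SDE
\begin{equation}\label{DDSDE}\tag{DDSDE}
dX_t=b(t,\Lc_{X_t},X_t)dt+\sigma(t,\Lc_{X_t},X_t)dB_t,\quad t\ge s,\quad \Lc_{X_s}=\zeta,
\end{equation}
where $\Lc_{X_t}$ is the law of $X_t$. Let $\Pc_0$ be a set of probability measures on $\R^d$, and suppose that a solution $\mu^{s,\zeta}$ to \eqref{FPE} is given for each $(s,\zeta)\in\R_+\times\Pc_0$. The aim is to represent these curves by solution laws $\PP_{s,\zeta}$ to \eqref{DDSDE} which form a nonlinear Markov process (Definition \ref{def:NMP}). The main theorem of \cite{RR}, Theorem 3.8 there, achieves this under two conditions. The first is the \emph{flow property}
\begin{equation}\label{flow}
\mu^{s,\zeta}_t\in\Pc_0,\qquad \mu^{s,\zeta}_t=\mu^{r,\mu^{s,\zeta}_r}_t,\qquad 0\le s\le r\le t,\ \zeta\in\Pc_0 .
\end{equation}
The second concerns the linear FPKE obtained by freezing $\mu^{s,\zeta}$ in the coefficients: $\mu^{s,\zeta}$ has to be an \emph{extreme point} of its set of solutions from $(s,\zeta)$. By \cite[Lem.~3.5]{RR}, this is a uniqueness condition, namely uniqueness among the solutions dominated by a multiple of $\mu^{s,\zeta}$. It has to be verified separately for each equation, and it can fail at every time, even for bounded continuous coefficients (Section \ref{sec:sharp}).

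\textbf{1.3 Goals of this paper.}
Our main result, Theorem \ref{thm:main}, removes the second condition and puts nothing in its place:
\begin{quote}
\emph{A family $\{\mu^{s,\zeta}\}$ of solutions to \eqref{FPE} is the family of marginals of a nonlinear Markov process of solution laws to \eqref{DDSDE} if and only if \eqref{flow} holds.}
\end{quote}
The coefficients are only Borel measurable, and $a$ may vanish. The integrability required of solutions is that of \cite{BRS}, which is weaker than the one in \cite{RR}. The linear counterpart is Theorem \ref{thm:super}: every probability solution to \eqref{intro:lin} with this integrability is the marginal curve of a \emph{Markov} weak solution to the SDE.

Both results rest on Theorem \ref{thm:select}, by which every nonempty compact convex set of path laws with common marginals that is closed under concatenation contains a Markov law. It is easy to make a law Markov at finitely many times. The difficulty is that the Markov property is lost in weak limits, because the composition of transition operators is only separately continuous. We regard the admissible transitions as weakly compact convex sets of contractions between the spaces $L^2(\mu_t)$, pass to a minimal such system, and show that it consists of single operators. Minimality allows us to refine discrete trajectories, and the use of strongly exposed points makes the refinements converge in norm.

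\textbf{1.4 Applications.}
Any solution theory for \eqref{FPE} which produces a flow now produces a nonlinear Markov process. We apply this to all McKean--Vlasov SDEs with bounded continuous coefficients, and to entropy solutions of scalar conservation laws. In the linear setting we show that the mimicking process of Gy\"ongy \cite{Gyo} and Brunick--Shreve \cite{BS} can always be chosen Markov, and that every curve of finite energy in the Wasserstein space over $\R^d$ has a Markov representation of minimal action. We also extend Kellerer's theorem \cite{Kel} on Markov martingales with given marginals to $\R^d$. Finally, we show by examples that the process in Theorem \ref{thm:main} need not be unique, and that there may be no strong Markov choice. One of these examples also gives a negative answer to a question in \cite[Sect.~3.3]{RR} on the Chapman--Kolmogorov equations.

\textbf{1.5 Related literature.}
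The recent constructions of nonlinear Markov processes in \cite{BLR,ORS} rely on uniqueness for the linearized equation. Under such a hypothesis and additional regularity, Beznea, C\^impean and R\"ockner \cite{BCR} construct a right process. Their conclusion is stronger than ours, and it is false in our generality. Abedi, Bechtold and Rehmeier \cite{ABR} obtain different nonlinear Markov processes for one PDE by writing it as an FPKE in different ways.

Without uniqueness, Markov laws with prescribed marginals have been found in special situations. Entropy minimization produces them when some admissible law has finite entropy with respect to a Markov reference law, see \cite{BL} and also \cite{ABG}. Boubel and Juillet \cite{BJ1,BJ2} represent Wasserstein curves over $\R$ by their Markov-quantile process and leave the case $d\ge2$ open. Pitcho obtains Markov laws as limits of successive Markovianizations under a regularity hypothesis on the initial path measure \cite{Pit1}. He also proves existence and uniqueness of an incompressible Markov representation for divergence-free fields which are $BV$ outside a closed countable set of times \cite{Pit2}.

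The idea of selecting from compact sets of transitions which are closed under composition is due to Kellerer \cite{Kel}. He obtains the joint continuity that his argument needs from a Lipschitz property, which is special to $d=1$. Our use of a minimal object together with small slices is in the spirit of the proof of Ryll-Nardzewski's theorem by Namioka and Asplund \cite{NA}. That extremality can turn weak into strong convergence is familiar from differential inclusions, see e.g.\ \cite{DP}.

\textbf{1.6 Structure of the paper.}
Section \ref{sec:def} recalls nonlinear Markov processes and describes them in terms of Markov laws. Subsection \ref{sec:eq} fixes the notions of solution, and Subsection \ref{sec:main} contains the main results. Their Hilbert space ingredient is proved in Subsection \ref{sec:hilbert}, and linear consequences are drawn in Subsection \ref{sec:linear}. Section \ref{sec:appl} is devoted to nonlinear applications and to the examples.

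\subsubsection*{Notation}
We set $\R_+=[0,\infty)$ and write $\Pc$ for the Borel probability measures on $\R^d$ with the weak topology. The space $\Omega_s=C([s,\infty),\R^d)$ carries the topology of locally uniform convergence. On any path space, $\pi_t$ is the evaluation at time $t$, and $\Pi_r$ is the restriction of paths to times $t\ge r$. The $\sigma$-algebras $\Fc_{\le r}$, $\Fc_{\ge r}$ and $\Fc_{u,v}$ are generated by the $\pi_t$ with $t\le r$, $t\ge r$ and $u\le t\le v$, respectively. They are neither completed nor made right-continuous. The word \emph{marginals} always refers to one-dimensional time marginals.

\section{Nonlinear Markov processes: Definition and relation to Markov laws}\label{sec:def}

We use \cite[Def.~2.1]{RR}, with the initial condition made explicit.

\begin{dfn}\label{def:NMP}
Let $\Pc_0\subseteq\Pc$. For $(s,\zeta)\in\R_+\times\Pc_0$, let $\PP_{s,\zeta}$ be a probability measure on $\Omega_s$ whose marginals $\mu^{s,\zeta}_t$ belong to $\Pc_0$ and satisfy $\mu^{s,\zeta}_s=\zeta$. This family is a \emph{nonlinear Markov process} if for all $0\le s\le r\le t$, $\zeta\in\Pc_0$ and Borel sets $A\subseteq\R^d$
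\begin{equation}\label{MP}\tag{MP}
\PP_{s,\zeta}(\pi_t\in A\,|\,\Fc_{s,r})=p_{(s,\zeta),(r,\pi_r)}(\pi_t\in A)\qquad \PP_{s,\zeta}\text{-a.s.},
\end{equation}
where $y\mapsto p_{(s,\zeta),(r,y)}$ is a regular version of $\PP_{r,\mu^{s,\zeta}_r}[\,\cdot\,|\,\pi_r=y]$.
\end{dfn}

Let $E$ be a Polish space, $I\subseteq\R$ an interval, and $\mu=(\mu_t)_{t\in I}$ a family of Borel probability measures on $E$. We denote by $\Mc(\mu)$ the set of laws on the product $\sigma$-algebra of $E^I$ with marginals $\mu_t$. It carries the topology of weak convergence of finite-dimensional distributions, in which it is compact by the theorems of Prokhorov, Tychonoff and Kolmogorov.

For $P,Q\in\Mc(\mu)$ and $r\in I$, the \emph{concatenation} $P\otimes_rQ\in\Mc(\mu)$ is the law which equals $P$ on $\Fc_{\le r}$, equals $Q$ on $\Fc_{\ge r}$, and makes these $\sigma$-algebras conditionally independent given $\pi_r$. It is obtained by gluing finite-dimensional distributions along $\mu_r$. For bounded $\Fc_{\le r}$-measurable $F$ and $Q$-integrable $\Fc_{\ge r}$-measurable $G$,
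\begin{equation}\label{concat}
\E_{P\otimes_rQ}[FG]=\E_Q[f(\pi_r)G],\qquad\text{where } f(\pi_r)=\E_P[F\,|\,\pi_r].
\end{equation}
Thus $P$ need only be given up to time $r$, and $Q$ from time $r$ on. We call $P$ a \emph{Markov law} if $P=P\otimes_rP$ for all $r\in I$. This is the ordinary Markov property of $(\pi_t)_{t\in I}$ in its natural filtration.

We identify a law on $\Omega_s$ with the law on $(\R^d)^{[s,\infty)}$ that has the same finite-dimensional distributions. This identification is injective, affine and continuous. The concatenation of two laws on continuous paths is again a law on continuous paths.

\begin{prop}\label{prop:equiv}
A family $(\PP_{s,\zeta})$ with marginals as in Definition \ref{def:NMP} is a nonlinear Markov process if and only if each $\PP_{s,\zeta}$ is a Markov law and
\begin{equation}\label{consistent}
\PP_{s,\zeta}\circ\Pi_r^{-1}=\PP_{r,\mu^{s,\zeta}_r},\qquad 0\le s\le r,\ \zeta\in\Pc_0 .
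\end{equation}
In this case the marginals satisfy \eqref{flow}.
\end{prop}

\begin{proof}
If \eqref{consistent} holds, the right-hand side of \eqref{MP} is $\PP_{s,\zeta}(\pi_t\in A\,|\,\pi_r)$. For a Markov law it equals the left-hand side.

Conversely, assume \eqref{MP}. Its right-hand side is a function of $\pi_r$, so $\PP_{s,\zeta}$ is a Markov law. Moreover, $(\pi_r,\pi_t)$ has the same distribution under $\PP_{s,\zeta}$ and $\PP_{r,\mu^{s,\zeta}_r}$, which gives \eqref{flow}. It follows that for $r\le u\le t$, under either side of \eqref{consistent}, the pair $(\pi_u,\pi_t)$ is distributed as under $\PP_{u,\mu^{s,\zeta}_u}$. Two Markov laws with the same two-dimensional distributions coincide.
\end{proof}

\section{Construction of nonlinear Markov processes: Main result}

\subsection{Equations and solutions}\label{sec:eq}

Let $b$ and $\sigma$ be Borel maps on $\R_+\times\Pc\times\R^d$ with values in $\R^d$ and $\R^{d\times d}$. Put $a=\frac12\sigma\sigma^T$ and
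\[
L_{t,\nu}\varphi(x)=a_{ij}(t,\nu,x)\partial^2_{ij}\varphi(x)+b_i(t,\nu,x)\partial_i\varphi(x).
\]

\begin{dfn}\label{def:sol}
\begin{enumerate}
\item[(i)] A \emph{solution to \eqref{FPE} from $(s,\zeta)$} is a weakly continuous curve $\mu=(\mu_t)_{t\ge s}$ in $\Pc$ with the following two properties. First, with $a$ and $b$ evaluated at $(t,\mu_t,x)$,
\begin{equation}\label{int}
\int_s^T\!\!\int_{\R^d}\Big(|b|\one_{\{|x|\le R\}}+\frac{|a|+|\langle b,x\rangle|}{(1+|x|)^2}\Big)\mu_t(dx)\,dt<\infty\qquad\text{for all }T>s,\ R>0 .
\end{equation}
Second, $\int\varphi\,d\mu_t-\int\varphi\,d\zeta=\int_s^t\int L_{u,\mu_u}\varphi\,d\mu_u\,du$ for all $t\ge s$ and $\varphi\in C_c^2(\R^d)$.
\item[(ii)] A \emph{solution flow} is a family $\{\mu^{s,\zeta}\}_{(s,\zeta)\in\R_+\times\Pc_0}$ of solutions from $(s,\zeta)$ which satisfies \eqref{flow}.
\item[(iii)] For a solution $\mu=(\mu_t)_{t\ge s}$, we denote by $\Cc(\mu)$ the set of laws on $\Omega_s$ with marginals $\mu_t$ under which
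\[
M^\varphi_t:=\varphi(\pi_t)-\int_s^tL_{u,\mu_u}\varphi(\pi_u)\,du,\qquad t\ge s,
\]
is an $(\Fc_{s,t})$-martingale for every $\varphi\in C^2_c(\R^d)$.
\end{enumerate}
\end{dfn}

In \cite{RR}, solutions are required to satisfy $\int_s^T\int(|a|+|b|)\,d\mu_t\,dt<\infty$, which implies \eqref{int}.

\begin{rem}\label{rem:known}
We use two known facts.
\begin{enumerate}
\item[(i)] The elements of $\Cc(\mu)$ are exactly the path laws of weak solutions to \eqref{DDSDE} with marginals $\mu_t$. This is the usual equivalence of martingale problems and SDEs \cite[Ch.~5, Props.~4.6 and 4.11]{KS}. Note that by \eqref{int} and path continuity, $|a|+|b|$ is locally integrable in time along almost every path.
\item[(ii)] The superposition principle \cite[Thm.~1.1]{BRS} states that a weakly continuous probability solution to a linear FPKE on a compact time interval which satisfies \eqref{int} is the marginal curve of a solution to the martingale problem with continuous paths. As in \cite{BR}, we apply it to the coefficients $a(t,\mu_t,x)$ and $b(t,\mu_t,x)$.
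\end{enumerate}
\end{rem}

\subsection{Main result}\label{sec:main}

We begin with the selection theorem from which the main result, Theorem \ref{thm:main}, will be derived. It makes no reference to an equation, and the marginals need not be continuous in time.

\begin{theorem}\label{thm:select}
Let $E$ be a Polish space, $I\subseteq\R$ an interval, and $\mu=(\mu_t)_{t\in I}$ a family of Borel probability measures on $E$. Let $\Cc\subseteq\Mc(\mu)$ be nonempty, convex and compact, and assume that $P\otimes_rQ\in\Cc$ for all $P,Q\in\Cc$ and $r\in I$. Then $\Cc$ contains a Markov law.
\end{theorem}

Its core is a statement about operators. For sets $A,B$ of operators we write $AB=\{KK':K\in A,\ K'\in B\}$.

\begin{dfn}
Let $H_t$, $t\in I$, be separable real Hilbert spaces. A \emph{convex system} is a family $N=(N_{s,t})_{s\le t}$, indexed by $s,t\in I$, such that
\begin{enumerate}
\item[(i)] $N_{s,t}$ is a nonempty convex set of linear contractions $H_s\to H_t$ which is compact in the weak operator topology,
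\item[(ii)] $N_{t,t}=\{\Id\}$, and $N_{r,t}N_{s,r}\subseteq N_{s,t}$ for $s\le r\le t$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:hilbert}
For every convex system $N$ there are $U_{s,t}\in N_{s,t}$ such that $U_{r,t}U_{s,r}=U_{s,t}$ for all $s\le r\le t$ in $I$.
\end{prop}

The proof of this proposition is deferred to Subsection \ref{sec:hilbert}.

\begin{proof}[Proof of Theorem \ref{thm:select}]
Let $H_t=L^2(\mu_t)$. For $P\in\Cc$ and $s\le t$, define a contraction $K^P_{s,t}:H_s\to H_t$ by $(K^P_{s,t}f)(\pi_t)=\E_P[f(\pi_s)\,|\,\pi_t]$, that is,
\[
\langle K^P_{s,t}f,h\rangle_{H_t}=\E_P[f(\pi_s)h(\pi_t)] .
\]
The map $P\mapsto K^P_{s,t}$ is affine. It is continuous for the weak operator topology, because bounded continuous functions are dense in $H_s$ and $H_t$. By \eqref{concat}, $K^{P\otimes_rQ}_{s,t}=K^Q_{r,t}K^P_{s,r}$ for $s\le r\le t$. Hence the sets $N_{s,t}:=\{K^P_{s,t}:P\in\Cc\}$ form a convex system. Let $(U_{s,t})$ be given by Proposition \ref{prop:hilbert}. Being conditional expectations, these operators preserve boundedness and satisfy
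\begin{equation}\label{stoch}
U_{s,t}1=1,\qquad \int U_{s,t}f\,d\mu_t=\int f\,d\mu_s .
\end{equation}

For $\Delta=\{t_0<\dots<t_n\}\subseteq I$ and bounded Borel functions $f_0,\dots,f_n$, put $\phi_0=f_0$ and $\phi_k=f_k\cdot U_{t_{k-1},t_k}\phi_{k-1}$. Let $\Cc_\Delta$ be the set of $P\in\Cc$ such that
\begin{equation}\label{fdd}
\E_P\Big[\prod_{i=0}^nf_i(\pi_{t_i})\Big]=\int\phi_n\,d\mu_{t_n}\qquad\text{for all such } f_0,\dots,f_n .
\end{equation}
Varying $f_n$, we see that \eqref{fdd} implies
\begin{equation}\label{fdd2}
\E_P\Big[\prod_{i=0}^nf_i(\pi_{t_i})\,\Big|\,\pi_{t_n}\Big]=\phi_n(\pi_{t_n}).
\end{equation}
Each $\Cc_\Delta$ is nonempty. This is clear for $n=0$. If $P\in\Cc_\Delta$ and $t_{n+1}>t_n$, choose $Q\in\Cc$ with $K^Q_{t_n,t_{n+1}}=U_{t_n,t_{n+1}}$. Then $P\otimes_{t_n}Q\in\Cc_{\Delta\cup\{t_{n+1}\}}$ by \eqref{concat} and \eqref{fdd2}.

The set $\Cc_\Delta$ is closed, since \eqref{fdd} prescribes one finite-dimensional distribution. If $\Delta\subseteq\Delta'$, then $\Cc_{\Delta'}\subseteq\Cc_\Delta$: take $f_i=1$ at the additional times, and use \eqref{stoch} and $U_{r,t}U_{s,r}=U_{s,t}$. By compactness, some $P$ belongs to all $\Cc_\Delta$.

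Let $r=t_k$, $F=\prod_{i\le k}f_i(\pi_{t_i})$ and $G=\prod_{i>k}f_i(\pi_{t_i})$. Comparing \eqref{fdd} for $\{t_0,\dots,t_n\}$ and for $\{t_k,\dots,t_n\}$, and then using \eqref{fdd2}, we obtain
\[
\E_P[FG]=\E_P[\phi_k(\pi_r)G]=\E_P\big[\E_P[F\,|\,\pi_r]\,G\big].
\]
A monotone class argument gives $P=P\otimes_rP$. Since $r\in I$ is arbitrary, $P$ is a Markov law.
\end{proof}

The next lemma verifies the assumptions of Theorem \ref{thm:select} for $\Cc(\mu)$. No continuity of the coefficients is needed, because the marginals are fixed.

\begin{lem}\label{lem:C}
Let $\mu=(\mu_t)_{t\ge s}$ be a solution to \eqref{FPE}.
\begin{enumerate}
\item[(i)] Let $r\ge s$, $P\in\Cc(\mu)$ and $Q\in\Cc((\mu_t)_{t\ge r})$. Then $P\circ\Pi_r^{-1}\in\Cc((\mu_t)_{t\ge r})$ and $P\otimes_rQ\in\Cc(\mu)$.
\item[(ii)] $\Cc(\mu)$ is nonempty, convex, and compact for weak convergence on $\Omega_s$.
\end{enumerate}
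\end{lem}

\begin{proof}
(i) The first assertion is clear. The law $P\otimes_rQ$ has marginals $\mu_t$ and agrees with $P$ up to time $r$, so it suffices to consider increments of $M^\varphi$ over $[u,v]$ with $r\le u\le v$. Let $F$ be bounded and $\Fc_{s,r}$-measurable, and let $G$ be bounded and $\Fc_{r,u}$-measurable. By \eqref{concat},
\begin{equation}\label{martconcat}
\E_{P\otimes_rQ}\big[FG\,(M^\varphi_v-M^\varphi_u)\big]=\E_Q\big[f(\pi_r)G\,(M^\varphi_v-M^\varphi_u)\big]=0 .
\end{equation}
The products $FG$ generate $\Fc_{s,u}$, and (i) follows.

(ii) Convexity is clear. To obtain an element of $\Cc(\mu)$, apply Remark \ref{rem:known}(ii) on the intervals $[s+k,s+k+1]$, $k\ge0$, and concatenate successively, using \eqref{martconcat}.

\emph{Closedness.} Let $P_n\in\Cc(\mu)$ converge weakly to $P$. Then $P$ has marginals $\mu_t$. Let $u<v$, and let $G$ be bounded, continuous and $\Fc_{s,u}$-measurable. In $\E[G(M^\varphi_v-M^\varphi_u)]$, replace $L_{t,\mu_t}\varphi(x)$ by a bounded continuous function $\psi(t,x)$. Under every law with marginals $\mu_t$, the error is at most
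\[
\|G\|_\infty\int_u^v\!\!\int|L_{t,\mu_t}\varphi-\psi(t,\cdot)|\,d\mu_t\,dt ,
\]
which can be made arbitrarily small by \eqref{int}. After the replacement, the expectation is continuous in the law. Hence $\E_P[G(M^\varphi_v-M^\varphi_u)]=0$, and $P\in\Cc(\mu)$.

\emph{Tightness.} Fix $T>s$ and $\eps>0$. All constants and choices below are independent of $P\in\Cc(\mu)$. Under $P$, the process $\pi$ is a continuous semimartingale with drift $b\,dt$ and covariation $2a\,dt$. The function $V(x)=\log(1+|x|^2)$ satisfies
\[
|L_{t,\mu_t}V|+\langle a\nabla V,\nabla V\rangle\le C\,\frac{|a|+|\langle b,x\rangle|}{(1+|x|)^2}.
\]
It\^o's formula, Doob's inequality and \eqref{int} give $\E_P\sup_{[s,T]}|V(\pi_t)-V(\pi_s)|\le C'$. As the law of $\pi_s$ is fixed, there is $R$ such that $A:=\{\sup_{[s,T]}|\pi_t|\le R\}$ has probability at least $1-\eps$.

Put $h=(|a|+|b|)\one_{\{|x|\le R\}}$ and $\eta_k=\int_s^T\int h\one_{\{h>k\}}\,d\mu_t\,dt$, so that $\eta_k\to0$. Almost surely on $A$, we have $\pi_t-\pi_s=Y_t+Z_t$ for $t\le T$, where
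\[
Y_t=\int_s^t\one_{\{|\pi_u|\le R,\ h(u,\pi_u)\le k\}}\,d\pi_u,\qquad Z_t=\int_s^t\one_{\{h(u,\pi_u)>k\}}\,d\pi_u .
\]
Since $\E_P\sup_{[s,T]}|Z_t|\le C(\eta_k+\sqrt{\eta_k})$, we can fix $k$ with $P(\sup_{[s,T]}|Z_t|>\eps)\le\eps$. The process $Y$ has bounded coefficients, so $\E_P|Y_v-Y_u|^4\le C_k|v-u|^2$ on $[s,T]$. Let $\omega_\delta$ denote the modulus of continuity on $[s,T]$. By Kolmogorov's criterion, $P(\omega_\delta(Y)>\eps)\le\eps$ for some $\delta>0$. Then $P(\omega_\delta(\pi)>3\eps)\le3\eps$, which proves tightness.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Let $\Pc_0\subseteq\Pc$, and for each $(s,\zeta)\in\R_+\times\Pc_0$ let $\mu^{s,\zeta}$ be a solution to \eqref{FPE} from $(s,\zeta)$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\{\mu^{s,\zeta}\}_{(s,\zeta)\in\R_+\times\Pc_0}$ is a solution flow.
\item[(ii)] There is a nonlinear Markov process $(\PP_{s,\zeta})_{(s,\zeta)\in\R_+\times\Pc_0}$ such that each $\PP_{s,\zeta}$ is the path law of a weak solution to \eqref{DDSDE} with marginals $(\mu^{s,\zeta}_t)_{t\ge s}$.
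\end{enumerate}
Moreover, if (i) holds, every process as in (ii) for a subset of $\Pc_0$ extends to such a process for $\Pc_0$.
\end{theorem}

\begin{proof}
Proposition \ref{prop:equiv} shows that (ii) implies (i). Assume (i). Different curves of the flow may merge, so the Markov laws have to be chosen consistently.

By a \emph{partial selection} we mean a set $D\subseteq\R_+\times\Pc_0$ together with Markov laws $\PP_{s,\zeta}\in\Cc(\mu^{s,\zeta})$, $(s,\zeta)\in D$, such that for all $(s,\zeta)\in D$ and $r\ge s$ we have $(r,\mu^{s,\zeta}_r)\in D$ and \eqref{consistent} holds. The empty family is a partial selection. By Proposition \ref{prop:equiv}, so is any process as in (ii) for a subset of $\Pc_0$. By Zorn's lemma, every partial selection has a maximal extension. In view of Proposition \ref{prop:equiv} and Remark \ref{rem:known}(i), it remains to show that a maximal partial selection has $D=\R_+\times\Pc_0$.

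Let $(s,\zeta)\in\R_+\times\Pc_0$, $\mu=\mu^{s,\zeta}$ and $J=\{r\ge s:(r,\mu_r)\in D\}$. For $r\in J$ put
\[
\Cc_r=\{P\in\Cc(\mu):P\circ\Pi_r^{-1}=\PP_{r,\mu_r}\}.
\]
These sets are convex and compact. They are nonempty by Lemma \ref{lem:C}, because $\mu^{r,\mu_r}=(\mu_t)_{t\ge r}$. By \eqref{consistent}, $\Cc_r\subseteq\Cc_{r'}$ for $r\le r'$ in $J$. Therefore $\Cc:=\bigcap_{r\in J}\Cc_r$ is nonempty, convex and compact. If $J$ is empty, we take $\Cc=\Cc(\mu)$.

Let $P,Q\in\Cc$ and $u\ge s$. Then $P\otimes_uQ\in\Cc(\mu)$ by Lemma \ref{lem:C}(i), and for $r\in J$
\[
(P\otimes_uQ)\circ\Pi_r^{-1}=
\begin{cases}
Q\circ\Pi_r^{-1}, & u\le r,\\
\PP_{r,\mu_r}\otimes_u\PP_{r,\mu_r}, & u>r .
\end{cases}
\]
In both cases this equals $\PP_{r,\mu_r}$, in the second because $\PP_{r,\mu_r}$ is a Markov law. Thus $\Cc$ is closed under concatenation, and Theorem \ref{thm:select} provides a Markov law $P\in\Cc$.

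Assign to each $(r,\mu_r)$, $r\ge s$, the Markov law $P\circ\Pi_r^{-1}\in\Cc(\mu^{r,\mu_r})$. For $r\in J$ this is the law already assigned. We obtain a partial selection on $D\cup\{(r,\mu_r):r\ge s\}$, and maximality gives $(s,\zeta)\in D$.
\end{proof}

\begin{rem}
Under the assumptions of \cite[Thm.~3.8]{RR}, each $\Cc(\mu^{s,\zeta})$ is a singleton by \cite[Thm.~3.4]{RR}, so Theorem \ref{thm:main} gives back that result. In general our selection is not constructive. We do not claim that it is measurable in $(s,\zeta)$, and Definition \ref{def:NMP} does not require this.
\end{rem}

\subsection{Proof of Proposition \ref{prop:hilbert}}\label{sec:hilbert}

Order convex systems by termwise inclusion. By compactness, the termwise intersection of a totally ordered family of convex systems is a convex system. By Zorn's lemma we may therefore assume, \emph{throughout this subsection, that $N$ is minimal}. We shall show that each $N_{s,t}$ is then a singleton, which proves the proposition.

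We write $\cco$ for the closed convex hull in the weak operator topology. Composition is bilinear and separately continuous in this topology. Treating one factor at a time, we get
\begin{equation}\label{co}
(\cco A)(\cco B)\subseteq\cco(AB).
\end{equation}
Operators act componentwise on the Hilbert direct sums $H^n_s$, $n\in\N$, and remain contractions there. For $g\in H_s^n$, the set $N_{s,t}g=\{Kg:K\in N_{s,t}\}$ is convex and weakly compact. Diameters, distances and closed balls $\bar B(g,\rho)$ refer to the norm.

\begin{lem}\label{lem:min}
Let $s\le t$ in $I$.
\begin{enumerate}
\item[(i)] Suppose that nonempty sets $S_{u,v}\subseteq N_{u,v}$, $s\le u\le v\le t$, satisfy $S_{r,v}S_{u,r}\subseteq S_{u,v}$ for $u\le r\le v$. Then $\cco S_{u,v}=N_{u,v}$.
\item[(ii)] $N_{s,t}=\cco(N_{r,t}N_{s,r})$ for every $r\in[s,t]$.
\item[(iii)] If $s<t$ and $g\in H_s^n$, then $\diam(N_{s,r}g)\to0$ as $r\downarrow s$.
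\end{enumerate}
\end{lem}

\begin{proof}
(i) For $u\le v$ in $I$, define
\[
\tilde S_{u,v}=\begin{cases}
N_{v',v}\,S_{u',v'}\,N_{u,u'} & \text{if }[u,v]\cap[s,t]=[u',v']\ne\emptyset,\\
N_{u,v} & \text{if }[u,v]\cap[s,t]=\emptyset .
\end{cases}
\]
Then $\tilde S_{r,v}\tilde S_{u,r}\subseteq\tilde S_{u,v}$ for $u\le r\le v$. For $r\in[s,t]$ this follows from the assumption on $S$. For $r<s$, the factor $\tilde S_{u,r}=N_{u,r}$ is absorbed by the rightmost factor of $\tilde S_{r,v}$, and the case $r>t$ is symmetric. By \eqref{co}, the sets $\cco\tilde S_{u,v}$ form a convex system contained in $N$. Minimality gives
\begin{equation}\label{tildeS}
\cco\tilde S_{u,v}=N_{u,v}\qquad\text{for all }u\le v\text{ in }I .
\end{equation}
This proves (i), as $\tilde S_{u,v}=S_{u,v}$ for $u,v\in[s,t]$.

(ii) Apply \eqref{tildeS} with $[s,t]$ replaced by the one-point interval $\{r\}$ and $S_{r,r}=\{\Id\}$.

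(iii) The function $m(r)=\min\{\|Kg\|:K\in N_{s,r}\}$ is nonincreasing on $(s,t]$, because all operators are contractions. Let $m_*=\lim_{r\downarrow s}m(r)$. Put $S_{s,v}=\{K\in N_{s,v}:\|Kg\|\le m_*\}$ for $v\in(s,t]$, and $S_{u,v}=N_{u,v}$ for all other pairs. These sets are closed and convex, and they satisfy the assumptions of (i). Hence $\|Kg\|\le m_*$ for \emph{all} $K\in N_{s,r}$ and $r\in(s,t]$. For $K,K'\in N_{s,r}$, convexity and the parallelogram law give
\[
\|Kg-K'g\|^2=2\|Kg\|^2+2\|K'g\|^2-4\big\|\tfrac12(K+K')g\big\|^2\le4\big(m_*^2-m(r)^2\big),
\]
and the right-hand side tends to $0$ as $r\downarrow s$.
\end{proof}

We call $K\in N_{s,t}$ \emph{denting} if it lies in the strong operator closure of every set $R\subseteq N_{s,t}$ with $\cco R=N_{s,t}$.

\begin{lem}\label{lem:dent}
Each $N_{s,t}$ contains a denting operator.
\end{lem}

\begin{proof}
By a theorem of Lindenstrauss \cite{Lin}, every nonempty weakly compact convex subset $Z$ of a Hilbert space has a strongly exposed point $z$. This means that some continuous linear functional $\ell$ attains its maximum over $Z$ at $z$, and that $z_k\in Z$ and $\ell(z_k)\to\ell(z)$ imply $\|z_k-z\|\to0$.

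Let $(e_i)$ be dense in the unit ball of $H_s$, and define $\Theta:N_{s,t}\to\ell^2(\N;H_t)$ by $\Theta K=(2^{-i}Ke_i)_i$. This map is affine, and continuous from the weak operator topology to the weak topology. Let $\Theta K$ be strongly exposed in $\Theta(N_{s,t})$ by $\ell$. If $\cco R=N_{s,t}$, then $\sup_R\ell\circ\Theta=\ell(\Theta K)$. So there are $K_k\in R$ with $\Theta K_k\to\Theta K$ in norm. As the $K_k$ are contractions, $K_k\to K$ strongly.
\end{proof}

Our goal is a trajectory through a given vector, that is, a family $(g_r)_{r\in[s,t]}$ with $g_{r'}\in N_{r,r'}g_r$ for all $r\le r'$. We approximate it by trajectories on well-ordered sets of times. If $W\subseteq[s,t]$ is well-ordered by the order of $\R$ and contains $t$, each $w\in W\setminus\{t\}$ has a successor $w^+$ in $W$. The intervals $(w,w^+)$ are disjoint, so $W$ is countable.

\begin{dfn}
Let $s\le t$ in $I$, $g\in H_s^n$ and $\eps>0$. An \emph{$\eps$-chain from $g$ on $[s,t]$} consists of a closed well-ordered set $W\subseteq[s,t]$ containing $s$ and $t$, and of vectors $g_w\in H_w^n$, $w\in W$, with $g_s=g$, such that
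\begin{enumerate}
\item[(C1)] $g_w\in N_{v,w}g_v$ for all $v\le w$ in $W$,
\item[(C2)] for each $w\in W\setminus\{t\}$, there is a denting $K_w\in N_{w,w^+}$ with $g_{w^+}=K_wg_w$,
\item[(C3)] $\diam(N_{w,r}g_w)\le\eps$ for all $w\in W\setminus\{t\}$ and $r\in[w,w^+)$.
\end{enumerate}
We denote by $R_{s,t}(g,\eps)$ the set of $K\in N_{s,t}$ for which there is such a chain with $g_t=Kg$.
\end{dfn}

Chains can be prolonged in two ways. First, an $\eps$-chain from $g$ on $[s,r]$ followed by an $\eps$-chain from $g_r$ on $[r,t]$ is an $\eps$-chain on $[s,t]$. Hence
\begin{equation}\label{Rconcat}
R_{r,t}(Kg,\eps)\,K\subseteq R_{s,t}(g,\eps)\qquad\text{for all }K\in R_{s,r}(g,\eps).
\end{equation}
Second, consider a family of $\eps$-chains from $g$ which is totally ordered by prolongation, and whose final times have a supremum $w\in I$ that is not attained. Let $W_0$ be the union of their time sets. The sets
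\begin{equation}\label{limit}
N_{v,w}g_v,\qquad v\in W_0,
\end{equation}
are nonempty and weakly compact. They decrease in $v$, since $N_{v',w}g_{v'}\subseteq N_{v',w}N_{v,v'}g_v\subseteq N_{v,w}g_v$ for $v\le v'$. So their intersection is nonempty, and any $g_w$ in it yields an $\eps$-chain with time set $W_0\cup\{w\}$. Conditions (C2) and (C3) impose nothing new here, because $w$ is not a successor.

\begin{lem}\label{lem:dense}
$\cco R_{s,t}(g,\eps)=N_{s,t}$ for all $s\le t$ in $I$, $n\in\N$, $g\in H_s^n$ and $\eps>0$.
\end{lem}

\begin{proof}
We first show that $R_{s,t}(g,\eps)\ne\emptyset$. By the construction in \eqref{limit} and Zorn's lemma, among the $\eps$-chains from $g$ with final time at most $t$ there is one which cannot be prolonged. Suppose that its final time $w$ is less than $t$. By Lemma \ref{lem:min}(iii), there is $w^+\in(w,t]$ for which (C3) holds. Applying a denting operator in $N_{w,w^+}$ to $g_w$ then prolongs the chain, a contradiction. So $w=t$, and $g_t\in N_{s,t}g$ by (C1).

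Now put
\[
N'_{s,t}=\bigcap_{n\in\N}\ \bigcap_{g\in H^n_s}\ \bigcap_{\eps>0}\cco R_{s,t}(g,\eps).
\]
Given finitely many pairs $(g^j,\eps_j)$, let $g$ be the tuple formed by all components of all $g^j$, and let $\eps=\min_j\eps_j$. Deleting components turns an $\eps$-chain from $g$ into an $\eps_j$-chain from $g^j$. Thus $\emptyset\ne R_{s,t}(g,\eps)\subseteq\bigcap_jR_{s,t}(g^j,\eps_j)$. By compactness, $N'_{s,t}$ is nonempty. It is also convex and compact.

Let $s\le r\le t$ and $K'\in N'_{r,t}$, and fix $g$ and $\eps$. For every $K\in R_{s,r}(g,\eps)$ we have $K'\in\cco R_{r,t}(Kg,\eps)$, so \eqref{Rconcat} gives $K'K\in\cco R_{s,t}(g,\eps)$. Since $K\mapsto K'K$ is linear and continuous, this remains true for all $K\in\cco R_{s,r}(g,\eps)$, and in particular for $K\in N'_{s,r}$. As $g$ and $\eps$ are arbitrary, $N'_{r,t}N'_{s,r}\subseteq N'_{s,t}$. Hence $N'$ is a convex system, and $N'=N$ by minimality.
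\end{proof}

\begin{lem}\label{lem:refine}
Let $(g_w)_{w\in W}$ be an $\eps$-chain from $g$ on $[s,t]$, and let $\eps'>0$. Then there is an $\eps'$-chain $(g'_w)_{w\in W'}$ from $g$ on $[s,t]$ such that $W\subseteq W'$ and $\|g'_w-g_w\|\le\eps$ for all $w\in W$.
\end{lem}

\begin{proof}
Since $W$ is countable, there are $\delta_w>0$, $w\in W$, with sum at most $\eps$. Put $\eta_w=\sum_{v\in W,\,v<w}\delta_v$. By transfinite recursion over $w\in W$, we construct $\eps'$-chains from $g$ on $[s,w]$, each prolonging the previous ones, such that
\begin{equation}\label{err}
\|g'_w-g_w\|\le\eta_w .
\end{equation}
We start with $g'_s=g$.

Suppose that the chain has been constructed up to $w<t$. The operator $K_w$ from (C2) is denting. By Lemma \ref{lem:dense}, there is $K\in R_{w,w^+}(g'_w,\eps')$ with $\|Kg'_w-K_wg'_w\|\le\delta_w$. Append an $\eps'$-chain from $g'_w$ on $[w,w^+]$ which ends in $g'_{w^+}=Kg'_w$. Then
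\[
\|g'_{w^+}-g_{w^+}\|\le\delta_w+\|K_w(g'_w-g_w)\|\le\delta_w+\eta_w=\eta_{w^+}.
\]

Now let $w$ be a limit element of $W$. Since $W$ is closed, $w=\sup(W\cap[s,w))$. For $v\in W\cap[s,w)$, (C1) provides $K\in N_{v,w}$ with $g_w=Kg_v$, and then $\|Kg'_v-g_w\|\le\eta_v\le\eta_w$. So the weakly compact sets $N_{v,w}g'_v\cap\bar B(g_w,\eta_w)$ are nonempty. They decrease in $v$, and we choose $g'_w$ in their intersection. The times $v$ considered here are cofinal in the time set constructed so far. Hence $g'_w$ prolongs the chain to $[s,w]$ as in \eqref{limit}, and \eqref{err} holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hilbert}]
Fix $s<t$ in $I$ and $g\in H_s$. By Lemmas \ref{lem:dense} and \ref{lem:refine}, there are $2^{-k}$-chains $(g^k_w)_{w\in W_k}$ from $g$ on $[s,t]$, $k\in\N$, such that
\[
W_k\subseteq W_{k+1},\qquad \|g^{k+1}_w-g^k_w\|\le2^{-k}\quad\text{for }w\in W_k .
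\]
For $r\in[s,t]$, put
\[
w_k(r)=\max(W_k\cap[s,r]),\qquad C^k_r=N_{w_k(r),r}\,g^k_{w_k(r)} .
\]
By (C3), $\diam C^k_r\le2^{-k}$. For $r\in W_k$ we have $C^k_r=\{g^k_r\}$. For the remaining $r$, choose any $g^k_r\in C^k_r$. By (C1),
\begin{equation}\label{fromW}
g^k_r\in N_{v,r}g^k_v\qquad\text{whenever }v\in W_k\text{ and }v\le r\le t .
\end{equation}

\emph{Convergence.} Let $r\in[s,t]$ and $v=w_k(r)$. Since $v\in W_{k+1}$, \eqref{fromW} gives $g^{k+1}_r=Kg^{k+1}_v$ for some $K\in N_{v,r}$. As $Kg^k_v\in C^k_r$,
\[
\|g^{k+1}_r-g^k_r\|\le\|K(g^{k+1}_v-g^k_v)\|+\|Kg^k_v-g^k_r\|\le2^{1-k}.
\]
Hence $g^k_r$ converges in norm to some $g_r\in H_r$, for every $r\in[s,t]$, and $g_s=g$.

\emph{The limit is a trajectory.} Let $s\le r\le r'\le t$ and $v=w_k(r)$. The set
\[
Z=N_{r,r'}g^k_r+\bar B(0,2^{-k})
\]
is convex and weakly compact. It contains $N_{r,r'}C^k_r=N_{r,r'}N_{v,r}g^k_v$. By Lemma \ref{lem:min}(ii), it therefore contains $N_{v,r'}g^k_v$, and by \eqref{fromW} it contains $g^k_{r'}$. Consequently,
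\[
\dist\big(g^k_{r'},N_{r,r'}g_r\big)\le2^{-k}+\|g^k_r-g_r\|\longrightarrow0 .
\]
Since $N_{r,r'}g_r$ is closed, $g_{r'}\in N_{r,r'}g_r$.

\emph{Conclusion.} The sets $S_{r,r'}=\{K\in N_{r,r'}:Kg_r=g_{r'}\}$, $s\le r\le r'\le t$, are thus nonempty. They are closed and convex, and $S_{r',r''}S_{r,r'}\subseteq S_{r,r''}$. By Lemma \ref{lem:min}(i), $S_{s,t}=N_{s,t}$. In other words, all operators in $N_{s,t}$ agree on $g$. Since $g\in H_s$ was arbitrary, $N_{s,t}$ consists of a single operator $U_{s,t}$. The inclusion $N_{r,t}N_{s,r}\subseteq N_{s,t}$ now reads $U_{r,t}U_{s,r}=U_{s,t}$.
\end{proof}

\subsection{Implications for linear FPKEs and classical Markov processes}\label{sec:linear}

A single solution curve need not be part of a flow in order to have a Markov representation. Indeed, Theorem \ref{thm:select}, Lemma \ref{lem:C} and Remark \ref{rem:known}(i) immediately give the following.

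\begin{theorem}[Markovian superposition principle]\label{thm:super}
Let $(\mu_t)_{t\ge s}$ be a solution to \eqref{FPE}, or in particular to the linear equation \eqref{intro:lin}, in the sense of Definition \ref{def:sol}. Then the corresponding stochastic equation has a weak solution with marginals $\mu_t$ whose path law is a Markov law.
\end{theorem}

The first consequence adds the Markov property to the mimicking theorems of \cite{Gyo} and \cite[Cor.~3.7]{BS}.

\begin{cor}
Let $Z_t=Z_0+\int_0^t\beta_u\,du+\int_0^t\gamma_u\,dB_u$ be an It\^o process in $\R^d$ such that $\E\int_0^T(|\beta_u|+|\gamma_u|^2)\,du<\infty$ for all $T$. Let $b$ and $\sigma$ be Borel maps with $b(t,Z_t)=\E[\beta_t|Z_t]$ and $\sigma\sigma^T(t,Z_t)=\E[\gamma_t\gamma_t^T|Z_t]$ a.s.\ for a.e.\ $t$. Then $dX_t=b(t,X_t)dt+\sigma(t,X_t)dB_t$ has a weak solution with a Markov law such that $\Lc_{X_t}=\Lc_{Z_t}$ for all $t\ge0$.
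\end{cor}

\begin{proof}
By Jensen's inequality and It\^o's formula, $(\Lc_{Z_t})_{t\ge0}$ satisfies \eqref{int} and solves \eqref{intro:lin}. Apply Theorem \ref{thm:super}.
\end{proof}

For $d=1$, the next result is due to Boubel and Juillet \cite{BJ2}.

\begin{cor}
Let $(\mu_t)_{t\in[0,1]}$ be an absolutely continuous curve in the $2$-Wasserstein space over $\R^d$ with metric derivative $|\mu'|\in L^2(0,1)$. Then there is a process $X$ with a Markov law, absolutely continuous paths and marginals $\mu_t$, which has the minimal possible action $\E\int_0^1|\dot X_t|^2dt=\int_0^1|\mu'|^2(t)\,dt$.
\end{cor}

\begin{proof}
By \cite[Thm.~8.3.1]{AGS}, there is a Borel vector field $v$ with $\partial_t\mu_t+\divv(v_t\mu_t)=0$ and $\|v_t\|_{L^2(\mu_t)}=|\mu'|(t)$ for a.e.\ $t$. Set $\mu_t=\mu_1$ and $v_t=0$ for $t>1$, and apply Theorem \ref{thm:super} with $b=v$ and $\sigma=0$.
\end{proof}

Theorem \ref{thm:select} also applies where there is no FPKE. The following result is Kellerer's theorem \cite{Kel} when $d=1$. For mimicking martingales in $\R^d$ without the Markov property, see \cite{HR}.

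\begin{cor}\label{cor:kellerer}
Let $I\subseteq\R$ be an interval, and let $\mu_t\in\Pc$, $t\in I$, have finite first moments. Assume that $t\mapsto\int f\,d\mu_t$ is nondecreasing for every convex $f:\R^d\to\R$. Then there is a martingale with marginals $\mu_t$ which is Markov in its natural filtration.
\end{cor}

\begin{proof}
For finite $\Delta\subseteq I$, consider the set of laws in $\Mc(\mu)$ under which $(\pi_t)_{t\in\Delta}$ is a martingale in its own filtration. It is convex, and it is closed because the fixed marginals give uniform integrability. By Strassen's theorem \cite[Thm.~8]{Str}, two measures in convex order admit a martingale coupling. Gluing such couplings along $\Delta$ and taking the other coordinates independent shows that the set is nonempty.

These sets decrease as $\Delta$ grows. Their intersection, the set of martingale laws in $\Mc(\mu)$, is therefore nonempty, convex and compact. It is closed under concatenation by the computation \eqref{martconcat}, with $\pi$ in place of $M^\varphi$. Apply Theorem \ref{thm:select}.
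\end{proof}

\begin{rem}
The choice of filtration matters here. Pammer, Robinson and Schachermayer \cite{PRS} construct strong Markov martingales after a Gaussian regularization of the marginals, and give an example in $\R^4$ with no mimicking Markov martingale. They work with natural filtrations enlarged to satisfy the usual conditions, for which the Markov property is a stronger requirement than the one in Corollary \ref{cor:kellerer}.
\end{rem}

\section{Applications and examples}\label{sec:appl}

\subsection{Nonlinear FPKEs with bounded continuous coefficients}

The following is a nonlinear analogue of Krylov's Markov selection theorem. No uniqueness is assumed for \eqref{FPE} or for its linearizations.

\begin{cor}
Let $b$ and $\sigma$ be bounded and continuous on $\R_+\times\Pc\times\R^d$. Then there is a nonlinear Markov process $(\PP_{s,\zeta})_{(s,\zeta)\in\R_+\times\Pc}$ which consists of path laws of weak solutions to \eqref{DDSDE}.
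\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, we only need a solution flow with $\Pc_0=\Pc$. Flow selections for FPKEs are due to Rehmeier \cite{Reh}. We recall the standard argument, which follows \cite{Kry}.

Consider the weak solutions from $(s,\zeta)$, and the Euler approximations whose coefficients are frozen at $(t_k,\Lc_{X_{t_k}},X_{t_k})$ on each step. They all satisfy $\E|X_v-X_u|^4\le C|v-u|^2$ for $|v-u|\le1$, so their laws are tight. As the coefficients are bounded and continuous, weak limits of solution laws, and of Euler laws with vanishing step size, are solution laws. Thus the solution laws from $(s,\zeta)$ form a nonempty compact set. By Lemma \ref{lem:C}, their marginal curves make up the set $M_0^{s,\zeta}$ of all solutions to \eqref{FPE} from $(s,\zeta)$. So $M_0^{s,\zeta}$ is a nonempty compact subset of $C([s,\infty),\Pc)$.

Enumerate as $(\lambda_k,\varphi_k)_{k\ge1}$ all pairs of a positive integer and a function from a countable measure-determining subset of $C_b(\R^d)$. Let $M_k^{s,\zeta}$ be the set of maximizers of
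\[
\mu\mapsto\int_s^\infty e^{-\lambda_kt}\int\varphi_k\,d\mu_t\,dt
\]
in $M_{k-1}^{s,\zeta}$. We claim that for $\mu\in M_k^{s,\zeta}$ and $r\ge s$, the tail $(\mu_t)_{t\ge r}$ lies in $M_k^{r,\mu_r}$, and that replacing it by any element of $M_k^{r,\mu_r}$ gives an element of $M_k^{s,\zeta}$. This is clear for $k=0$. It passes from $k-1$ to $k$, because a tail which is not a maximizer could be replaced by a better one, while exchanging two maximizing tails does not change the value.

The set $\bigcap_kM_k^{s,\zeta}$ is nonempty by compactness, and it is a singleton $\{\mu^{s,\zeta}\}$ by uniqueness of Laplace transforms. The claim gives \eqref{flow}.
\end{proof}

\subsection{Nemytskii-type equations: Entropy solutions}

Let $F\in C^1(\R;\R^d)$ with $F(0)=0$, and consider the scalar conservation law
\[
\partial_tu+\divv F(u)=0 .
\]
Put $\tilde b(z)=F(z)/z$ for $z\ne0$ and $\tilde b(0)=F'(0)$. The equation is of type \eqref{FPE} with $\sigma=0$ and $b(t,\nu,x)=\tilde b(D\nu(x))$. Here $D\nu(x)$ is the upper limit of $\nu(B_{1/n}(x))/|B_{1/n}(x)|$ as $n\to\infty$ if this is finite, and $0$ otherwise. This function is Borel in $(\nu,x)$, and it is a density of $\nu$ whenever $\nu$ is absolutely continuous.

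Let $\Pc_0$ be the set of probability measures with bounded density. By Kru\v zkov's theory \cite{Kru}, \cite[Ch.~6]{Daf}, entropy solutions define a semigroup on $L^1\cap L^\infty$ with $L^1$-continuous orbits, which preserves mass and nonnegativity and does not increase the supremum norm. The drift is bounded along each orbit, so these solutions form a solution flow on $\Pc_0$. By Theorem \ref{thm:main}, in every dimension and for every such flux, they are the marginal densities of a nonlinear Markov process which consists of solution laws to
\[
\dot X_t=\tilde b\big(u(t,X_t)\big),\qquad \Lc_{X_t}=u(t,x)\,dx .
\]
No information on uniqueness for the linear equation $\partial_tv+\divv(\tilde b(u)v)=0$ is needed.

\subsection{Ill-posed equations: Sharpness of the main result}\label{sec:sharp}

Both examples below have $\sigma=0$ and a drift which does not depend on the measure.

\begin{enumerate}
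\item[(i)] \textbf{Failure of extremality and of the strong Markov property.}
We use the classical Peano example. Let $d=1$ and $b(x)=\min\{\sqrt{x^+},1\}$. Let $t\mapsto\Phi_t(x)$ be the largest solution to $\dot y=b(y)$, $y(0)=x$. For $x\ne0$ it is the only solution, and it never reaches $0$. The solutions starting at $0$ at time $s$ are $t\mapsto\Phi_{(t-\tau)^+}(0)$, where $\tau\in[s,\infty]$ is the departure time. For $\zeta\in\Pc$, put $m=\zeta(\{0\})$, $m_t=m/(1+m(t-s))$ and
\[
\mu^{s,\zeta}_t=\zeta|_{\R\setminus\{0\}}\circ\Phi_{t-s}^{-1}+m_t\delta_0+\int_s^tm_u^2\,\delta_{\Phi_{t-u}(0)}\,du .
\]
Since $\dot m_t=-m_t^2$, this curve is a mixture of integral curves of $b$, and so it solves \eqref{FPE}. The equation for $m_t$ is autonomous and $\Phi$ is a semiflow, so we obtain a solution flow with $\Pc_0=\Pc$. Theorem \ref{thm:main} applies to it.

Suppose that $m>0$. Conditioning the departure time of the atom to lie below or above its median gives two different solutions from $(s,\zeta)$ with average $\mu^{s,\zeta}$. As $m_t>0$ for all $t$, extremality fails at every time along this curve. Hence neither \cite[Thm.~3.8]{RR} nor \cite[Cor.~3.10]{RR} applies.

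The set $\Cc(\mu^{0,\delta_0})$ has exactly one element $P$, because the marginals force the departure time to satisfy $P(\tau\ge t)=1/(1+t)$. This law is not strong Markov for the right-continuous filtration $(\Fc_{0,t+})$. Otherwise there would be a Borel function $q$ such that
\[
P(\pi_{\theta+1}\ne0\,|\,\Fc_{0,\theta+})=q(\theta,\pi_\theta)\qquad P\text{-a.s.}
\]
for every finite stopping time $\theta$ of this filtration. Deterministic times give $q(t,0)=1/(2+t)$ for all $t$, whereas $\theta=\tau$ gives $q(\tau,0)=1$ a.s. Thus Theorems \ref{thm:main} and \ref{thm:super} become false if one asks for a right process as in \cite{BCR}. We do not know whether the Markov property can always be achieved at all stopping times of the smaller filtration $(\Fc_{0,t})$.

Finally, it is left open in \cite[Sect.~3.3]{RR} whether every solution flow of a linear FPKE with $\Pc_0=\Pc$ satisfies the Chapman--Kolmogorov equations. The present flow does not, since
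\[
\mu^{0,\delta_0}_2(\{0\})=\frac13\ne\frac14=\int\mu^{1,\delta_y}_2(\{0\})\,\mu^{0,\delta_0}_1(dy).
\]

\item[(ii)] \textbf{Failure of uniqueness.}
Let $d=2$, with $b(x)=(1,2x_2/x_1)$ for $x_1\ne0$ and $b(x)=(1,0)$ for $x_1=0$. Let $Z$ be a standard normal variable and $\xi$ an independent uniform sign. The processes
\[
X_t=\big(Z+t,\ \xi(Z+t)^2\big),\qquad X'_t=\big(Z+t,\ \xi(Z+t)|Z+t|\big)
\]
solve $\dot y=b(y)$. They have the same marginals $\nu_t$, but different path laws. For each fixed $t$, both $X_t$ and $X'_t$ almost surely determine $(Z,\xi)$, so both laws are Markov.

Put $\Pc_0=\{\nu_u:u\ge0\}$ and $\mu^{s,\nu_u}_t=\nu_{u+t-s}$. By Proposition \ref{prop:equiv}, the laws of $(X_{u+t-s})_{t\ge s}$ and the laws of $(X'_{u+t-s})_{t\ge s}$ form two different nonlinear Markov processes with the same coefficients and the same solution flow. Hence the uniqueness assertion of \cite{RR}, unlike the existence assertion, does need a hypothesis beyond the flow property. A one-dimensional example of non-unique Markov representations is given in \cite{BJ2}.
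\end{enumerate}

\end{document}
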